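\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ms}[1]{\mathscr{#1}}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\renewcommand{\O}{\ms O}
\renewcommand{\H}{\operatorname{H}}
\renewcommand{\phi}{\varphi}
\newcommand{\m}{\boldsymbol{\mu}}
\newcommand{\Tw}{\mathbf{Tw}}
\newcommand{\bM}{\mathbf M}
\newcommand{\bU}{\mathbf U}
\newcommand{\E}{\ms E}
\newcommand{\F}{\ms F}
\newcommand{\G}{\ms G}
\newcommand{\V}{\ms V}
\newcommand{\W}{\ms W}
\newcommand{\shom}{\ms H\!om}
\newcommand{\send}{\ms E\!nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{lem}{Lemma}[subsubsection]
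\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{para}[lem]{}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}

\title{Moduli of twisted sheaves on compact complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study twisted sheaves of fixed rank and determinant and large discriminant on compact complex surfaces which need not be algebraic. For every surface, twisting class, and Gauduchon metric, the moduli stack is normal, l.c.i., and of the expected dimension along the semistable locus. We also prove irreducibility, except on surfaces of class VII without non-constant meromorphic functions, where we leave it open. Thus the asymptotic theorems of Gieseker--Li, O'Grady, and Lieblich hold on all compact K\"ahler surfaces and on all elliptic surfaces. The main tools are dimension estimates which use no ample divisor and a correspondence between twisted sheaves on elliptic surfaces related by logarithmic transformations.
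\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A moduli space of sheaves on a projective surface may be reducible or non-reduced, but these pathologies disappear when the discriminant is large. Donaldson \cite{donaldson} proved generic smoothness in rank 2. Gieseker and Li \cite{gieseker-li} and O'Grady \cite{ogrady} proved normality and irreducibility in every rank, and Langer \cite{langer} treated positive characteristic. The main theorem of Lieblich's paper \cite{lieblich} is the corresponding statement for twisted sheaves on an optimal $\m_n$-gerbe over a projective surface. He removed the optimality hypothesis in \cite{orbifold}. In this paper we work over $\C$ and address the remaining geometric hypothesis, projectivity.

The algebraic proofs rest on restriction to curves of large degree, whereas a compact complex surface may contain no curve at all. The literature on non-algebraic surfaces known to us concerns particular classes of surfaces. Perego and Toma \cite{perego-toma} prove irreducibility on any K3 surface, with no condition on the size of the discriminant, when the rank is prime to $c_1$ and the K\"ahler class is generic. Bundles of rank 2 on non-K\"ahler elliptic surfaces have been described by means of spectral curves in \cite{braam-hurtubise} and \cite{brinzanescu-moraru}, and smoothness criteria are given in \cite{boulter-moraru}. On an arbitrary 4-manifold, Taubes \cite{taubes} shows that two instantons become connected after enough charge is added. This does not give connectedness for any fixed charge.

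Let $X$ be a compact complex surface, of algebraic dimension $a(X)$, with a Gauduchon metric. Fix a $\m_n$- or $\O_X^\times$-gerbe on $X$, a rank $r\geq 2$, and a determinant, that is, an $r$-fold twisted invertible sheaf. Write $\Tw(\Delta)$ for the analytic stack of torsion free twisted sheaves with this rank and determinant and with discriminant $2rc_2-(r-1)c_1^2=\Delta$.

\begin{theorem}
For all sufficiently large $\Delta$ there is an open substack $\bM(\Delta)\subset\Tw(\Delta)$ which contains every slope-semistable sheaf and has the following properties.
\begin{enumerate}
\item It is normal, generically smooth, and l.c.i., of pure dimension $\Delta-(r^2-1)\chi(\O_X)$. The slope-stable sheaves are dense in it.
\item Suppose that $X$ is not a surface of class VII with $a(X)=0$. Then $\bM(\Delta)$ is non-empty and irreducible for $\Delta$ in one residue class modulo $2r$, and it is empty otherwise. The stable locus and the semistable locus are connected.
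\item Suppose that $X$ is not algebraic. Then $\bM(\Delta)$ and the bound on $\Delta$ are independent of the metric. The stack $\bM(\Delta)$ contains every simple sheaf, and it is all of $\Tw(\Delta)$ if $a(X)=0$. Its singular locus, and the locus of sheaves having a subsheaf of rank strictly between $0$ and $r$, have codimension at least $c\Delta$ for a constant $c>0$.
\end{enumerate}
\end{theorem}

Part (2) applies to every K\"ahler surface, every elliptic surface, and every surface of non-negative Kodaira dimension. We state the theorem for a neighborhood of the semistable locus because, on a non-K\"ahler surface, semistability is not an open condition. For ordinary vector bundles we obtain the following.

\begin{corollary}
Let $X$ be as in (2) and let $L\in\Pic(X)$. For $c_2\gg0$, the moduli space of stable vector bundles on $X$ of rank $r$, determinant $L$, and second Chern class $c_2$ is an irreducible, normal, l.c.i.\ complex space of the expected dimension.
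\end{corollary}

One would like (2) to hold with no exception. We have not been able to decide irreducibility for class VII surfaces of algebraic dimension 0; for them we prove only (1) and (3). We also make no attempt to compute the bound on $\Delta$. The case of a projective surface polarized by an ample divisor is Lieblich's theorem, and we use it as an input.

The local statements come from infinitesimal estimates in the spirit of \cite{donaldson}. They extend the dimension count by which B\u anic\u a and Le Potier \cite{banica-lepotier} produced bundles without subsheaves of lower rank. Irreducibility is proved by comparison with a projective surface. For K3 surfaces and tori we rotate the complex structure, as in \cite{huybrechts-schroer} and \cite{perego-toma}. An elliptic surface need not deform to a projective one, but we can make it projective by regluing finitely many fibers in the manner of Kodaira \cite{kodaira}. We show that sufficiently general sheaves can be reglued along with the surface. There are infinitely many discrete choices in this process, and we join them by a variant of the last step in the irreducibility proof of \cite{lieblich}. Both comparisons can turn ordinary sheaves into twisted ones, so twisted sheaves are needed even for the corollary.

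Section \ref{S:twisted} contains the foundations, an estimate for filtered sheaves, and the projective case with a real polarization. Section \ref{S:nonalg} treats non-algebraic surfaces, first locally and then globally.

\section*{Notation}

A \emph{surface} is a compact connected complex manifold of dimension 2, and $K$ is its canonical bundle. We use \cite{bhpv} for the classification of surfaces and for elliptic fibrations. \emph{Class VII} means $b_1=1$ and Kodaira dimension $-\infty$; minimality is not assumed.

Sheaves are coherent and analytic, and stability means slope stability. A torsion free sheaf $\F\neq0$ is \emph{irreducible} if it has no subsheaf of rank strictly between $0$ and $\rk\F$. Such a sheaf is simple, and it is stable for every metric.

We write $\hom$ and $\ext$ for the dimensions of $\Hom$ and $\Ext$. A subscript $0$ denotes the traceless part. Implied constants in $O(\,\cdot\,)$ may depend on the surface, the gerbe, $r$, and other fixed data, but never on $\Delta$ or on the sheaf.

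\section{Twisted sheaves}\label{S:twisted}

\subsection{Preliminaries: the analytic setting}

\subsubsection{Gerbes and discriminants}

We describe twisted sheaves by local sheaves and gluing data, as in \cite[\S2.1.3]{lieblich}.

\begin{remark}\label{R:normalize}
Let $\alpha$ be a 2-cocycle with values in $\O_X^\times$, and let $L$ be an $\alpha^r$-twisted invertible sheaf. Choosing $r$th roots of the transition functions of $L$ on a fine covering gives a twisted invertible sheaf $L^{1/r}$. Tensoring with its inverse turns $\alpha$-twisted sheaves of rank $r$ and determinant $L$ into sheaves of trivial determinant, twisted by a cocycle with values in $\m_r$. This preserves stability and the discriminant.
\end{remark}

From now on we therefore fix a $\m_r$-gerbe on $X$, with class $w\in\H^2(X,\m_r)$. The objects of $\Tw(\Delta)=\Tw_X(\Delta)$ are torsion free twisted sheaves of rank $r$ with trivialized determinant. We put
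$$d=\Delta-(r^2-1)\chi(\O_X).$$

\begin{para}
If some $\Tw(\Delta)$ is non-empty, then taking a reflexive hull gives a locally free twisted sheaf $\V$. By Schuster's theorem \cite{schuster}, every coherent sheaf on $X$ is a quotient of a vector bundle. Applying this to $\F\otimes\V^\vee$ shows that every twisted sheaf $\F$ has a finite locally free resolution. Thus Serre duality and the Riemann-Roch formula are available.

Since the cocycle is locally constant, twisted bundles carry connections and have real Chern classes. The sheaf $(\det\F)^{\otimes r}$ is an ordinary invertible sheaf. It determines $c_1(\F)\in\NS(X)_\Q$ and the degree of $\F$ for a Gauduchon metric. Let $\Delta(\F)=c_1(\F)^2-2\rk(\F)\ch_2(\F)$. If $\G_1,\G_2$ have ranks $r_1,r_2>0$ and $\xi=c_1(\G_2)/r_2-c_1(\G_1)/r_1$, then
\begin{equation}\label{E:rr}
\chi(\G_1,\G_2)=r_1r_2\left(\frac{\xi^2-\xi K}{2}+\chi(\O_X)\right)-\frac{r_2\Delta(\G_1)}{2r_1}-\frac{r_1\Delta(\G_2)}{2r_2}.
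\end{equation}
\end{para}

\begin{lem}\label{L:quot}
Let $\V\in\Tw(\Delta)$ be locally free.
\begin{enumerate}
\item The subsheaves of $\V$ of colength $\ell$ form a connected family of dimension $\ell(r+1)$, and they belong to $\Tw(\Delta+2r\ell)$.
\item Let $N$ be an invertible sheaf and $D$ an effective divisor. For every large $\ell$, one of these subsheaves $\E$ is locally free along $D$ and has $\Hom(\E,\E\otimes N)_0=0$.
\item If $\Tw(\Delta')\neq\emptyset$, then $\Delta'\equiv\Delta\pmod{2r}$.
\end{enumerate}
\end{lem}
\begin{proof}
The space of quotients is proper over $\operatorname{Sym}^\ell X$. Its fibers are products of punctual Quot schemes, and the punctual scheme of length $j$ is irreducible of dimension $rj-1$ \cite{ellingsrud-lehn}. This gives (1).

For (2), a non-zero traceless $\phi:\E\to\E\otimes N$ fails to preserve some hyperplane in the fiber of $\E$ at a general point. Let $\E'$ be the corresponding subsheaf of colength 1. By Hartogs' theorem, $\Hom(\E',\E'\otimes N)$ is a subspace of $\Hom(\E,\E\otimes N)$, and it does not contain $\phi$. Now iterate. Once the traceless part is 0, it remains so.

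For (3), since $\mathrm{SU}(r)$ is 2-connected, two smooth twisted $\mathrm{SU}(r)$-bundles are isomorphic outside a ball. Regluing the ball by a generator of $\pi_3(\mathrm{SU}(r))$ changes $\Delta$ by $\pm2r$.
\end{proof}

\subsubsection{Deformations and dimensions}

\begin{para}\label{P:deformations}
Pulling back to $\mathbf P(\V)$ and tensoring with the tautological twisted line bundle identifies twisted sheaves with an open substack of the sheaves on a compact complex manifold; see \cite{yoshioka} and \cite[\S4]{perego-toma}. The standard analytic existence theorems therefore apply to them. These are the existence of semiuniversal deformations \cite{siu-trautmann}, openness of versality \cite{bingener}, representability of $\Hom$ by a linear space \cite{flenner}, and the fact that relative Douady spaces have countable topology \cite{fujiki}. In particular $\Tw(\Delta)$ is an analytic stack.

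A \emph{chart} is a smooth morphism $S\to\Tw(\Delta)$, of some constant relative dimension $e$, from a complex space with countable topology. The kernel of its Kodaira-Spencer map has dimension at most $e$ at each point. Every $\E$ lies in a chart with $e=\hom(\E,\E)_0$ which is cut out by $\ext^2(\E,\E)_0$ equations in an open subset of $\Ext^1(\E,\E)_0$ (compare \cite[2.A.11, \S4.5]{h-l}). By \eqref{E:rr}, every local component of $\Tw(\Delta)$ has dimension at least $d$, and the stack is l.c.i.\ wherever its dimension is $d$. It is smooth of dimension $d$ at \emph{unobstructed} points, that is, those with $\Hom(\E,\E\otimes K)_0=0$.

Suppose that $\E$ is locally free along a curve $D$ and that $\Hom(\E,\E\otimes K(D))_0=0$. Then $\E$ is unobstructed and $\Ext^1(\E,\E)_0\to\H^1(D,\send(\E|_D))_0$ is surjective. Hence restriction to the stack of twisted bundles with trivialized determinant on $D$ is smooth at $\E$.
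\end{para}

The loci we wish to discard are not known to be closed, so we use the following notion of dimension.

\begin{defn}
For a set $Z$ of points of $\Tw(\Delta)$, we write $\dim Z\leq m$ if the preimage of $Z$ in every chart is contained in a countable union of locally closed submanifolds of dimension at most $m+e$.
\end{defn}

\begin{lem}\label{L:dim}
Let $Z$ be a set of points and $\bM$ an open substack of $\Tw(\Delta)$.
\begin{enumerate}
\item If $Z$ is covered by countably many families with bases of dimension at most $m$, then $\dim Z\leq m$. The converse holds if $Z$ consists of simple locally free sheaves.
\item Suppose that over each chart $S$ there is a complex space $Q\to S$, with countable topology, with the following property: each point of $S$ representing some $\E\in Z$ lifts to a point $q$ at which $T_qQ\to\Ext^1(\E,\E)$ has rank at most $m$. Then $\dim Z\leq m$.
\item If $\bM$ is smooth of dimension $d$ outside a set of dimension at most $d-2$, then it is normal and l.c.i.\ of pure dimension $d$.
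\item If $\dim Z<d$, then $\bM\setminus Z$ is dense in $\bM$. If in addition $\bM$ is connected and normal, then every subset of $\bM$ containing $\bM\setminus Z$ is connected.
\end{enumerate}
\end{lem}
\begin{proof}
Given a holomorphic map from a space with countable topology, the source is a countable union of submanifolds, each of which is mapped submersively onto a submanifold of the target. This proves (2). Applied to $S\times_{\Tw}B$, where $B$ is the base of a family, it proves the first half of (1). For the converse, the $\bar\partial$-operators on countably many smooth bundles form a separable metric space. By Kuranishi's construction, countably many charts with $e=0$ thus cover the simple locally free sheaves.

In (3) no component lies in the exceptional set. So $\bM$ has pure dimension $d$, is l.c.i., and is normal by Serre's criterion. The density in (4) is Baire's theorem. For connectedness, two points of a connected manifold can be joined by a path whose interior avoids a given countable union of submanifolds of real codimension at least 2. Apply this to the regular loci of connected charts.
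\end{proof}

\subsection{Dimension estimates}

\subsubsection{Filtered sheaves}

Let $0=\E_0\subset\dots\subset\E_n=\E$ be a filtration of $\E\in\Tw(\Delta)$, with $n\geq2$ and with torsion free factors $\G_i$ of rank $r_i>0$. Put $\xi_{ij}=c_1(\G_j)/r_j-c_1(\G_i)/r_i$.

Choose a locally free sheaf surjecting onto each $\E_i$ and take the direct sum. This gives a filtered locally free resolution of $\E$ whose graded pieces are locally free resolutions of the $\G_i$. Let $\ms C$ be its endomorphism complex, let $\ms C_-$ be the subcomplex preserving the filtration, and let $\ms C_+=\ms C/\ms C_-$. Then $\ms C_+$ is an iterated extension of the complexes $\R\shom(\G_i,\G_j)$ with $i<j$. Hence $\ms H:=\ms H^0(\ms C_+)$ is an iterated extension of subsheaves of the $\shom(\G_i,\G_j)$. In particular it is torsion free of rank at most $r^2$.

\begin{prop}\label{P:filtered}
Fix $b>0$. Let $Z$ be the set of $\E\in\Tw(\Delta)$ having such a filtration for which
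\begin{enumerate}
\item[(i)] $\Delta(\G_i)\geq0$ and $(\xi_{ij}K)^2\leq-b\,\xi_{ij}^2$ for all $i$ and $j$;
\item[(ii)] each of $\hom(\E,\E)$, $\hom(\E,\E\otimes K)$, $\hom(\G_i,\G_i\otimes K)$, and $h^0(\ms H\otimes K)-h^0(\ms H)$ is at most $b$.
\end{enumerate}
Then $\dim Z\leq\left(1-\frac1{2r}\right)\Delta+O(1)$.
\end{prop}
\begin{proof}
We apply \ref{L:dim}(2) to the relative Douady space of flags. A first-order deformation along which the filtration extends lies in the kernel of
$$\lambda:\Ext^1(\E,\E)\to\H^1(\ms C_+)$$
(see \cite[2.A.12]{h-l}). By (ii) we have $\ext^1(\E,\E)=\Delta+O(1)$. It therefore suffices to show that $\rk\lambda\geq\Delta/2r-O(1)$.

The cokernel of $\lambda$ embeds in $\H^2(\ms C_-)$. The trace pairing identifies the dual of $\ms C_-$ with an extension of $\ms C_+$ by $\bigoplus\R\shom(\G_i,\G_i)$. By Serre duality,
$$h^2(\ms C_-)\leq h^0(\ms H\otimes K)+\sum_i\hom(\G_i,\G_i\otimes K).$$
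Since $h^1(\ms C_+)\geq h^0(\ms H)-\chi(\ms C_+)$, we get
$$\rk\lambda\geq-\sum_{i<j}\chi(\G_i,\G_j)-(r+1)b.$$
By (i) we have $\xi_{ij}^2\leq0$ and $|\xi_{ij}K|\leq(b-\xi_{ij}^2)/2$. Thus \eqref{E:rr} gives
$$-\sum_{i<j}\chi(\G_i,\G_j)\geq\frac12\sum_i\frac{\Delta(\G_i)}{r_i}-\frac14\sum_{i<j}r_ir_j\xi_{ij}^2-O(1).$$
Additivity of the Chern character gives
$$\frac{\Delta}{r}=\sum_i\frac{\Delta(\G_i)}{r_i}-\frac1r\sum_{i<j}r_ir_j\xi_{ij}^2.$$
As $r\geq2$, the required bound follows.
\end{proof}

\subsubsection{Changing the polarization on a projective surface}

Here $X$ is projective and $H$ is a very ample divisor. By GAGA the analytic stacks are the analytifications of the algebraic ones. We use the following case of the main theorem of \cite{orbifold}.

\begin{thm}[Lieblich]\label{T:lieblich}
The stack of $H$-semistable sheaves in $\Tw(\Delta)$ is non-empty for some $\Delta$. For all sufficiently large $\Delta$ it is normal and integral whenever it is non-empty.
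\end{thm}

Apply \ref{L:quot} to the reflexive hull of a semistable sheaf. It shows that this stack has an unobstructed point for all large $\Delta$ in the appropriate class modulo $2r$. Its dimension is then $d$.

We need a version which is uniform over a non-compact set of polarizations. Fix $\kappa\geq|HK|$ and consider the convex set of real ample classes
$$P=\{A\in\NS(X)_\R : A-H\text{ is nef and }|AK|\leq\kappa\}.$$
Let $\bM(\Delta)$ consist of the sheaves which are semistable for some $A\in P$.

\begin{prop}\label{P:projective}
For large $\Delta$, the substack $\bM(\Delta)$ is Zariski open. If it is non-empty, it is integral, normal, and l.c.i.\ of dimension $d$. Outside a set of dimension at most $\left(1-\frac1{2r}\right)\Delta+O(1)$, its points are stable for every $A\in P$.
\end{prop}
\begin{proof}
Let $\F$ range over the subsheaves of a given rank of the members of a bounded family. Then $rc_1(\F)$ is a fixed class minus an effective one. So only finitely many classes $c_1(\F)$ have degree above a given bound somewhere on a given compact subset of the ample cone. This has two consequences. First, in such a family $A$-semistability is equivalent to semistability for a suitable rational class, so it is an open condition. Second, the maximal slope of a subsheaf of $\E$ of rank less than $r$ is attained, and it is a continuous function of $A$.

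If $\E\in\bM(\Delta)$ is not stable for all classes in $P$, it is therefore properly semistable for some $A\in P$. We check that a Jordan-H\"older filtration of $\E$ satisfies the hypotheses of \ref{P:filtered}, with $b$ independent of $A$ and $\E$.

Since $\xi_{ij}A=0$ and $A^2\geq H^2$, the Hodge index theorem gives $\xi_{ij}^2\leq0$ and
$$(\xi_{ij}K)^2\leq-\xi_{ij}^2\,(\kappa^2/H^2-K^2).$$
Choose a rational class $A'$ so close to $A$ that the $\G_i$ are $A'$-stable, $2A'-H$ is ample, and $(\xi_{ij}+K)A'\leq\kappa+1$ for all $i,j$. There is a smooth finite cover of $X$ which carries an invertible twisted sheaf \cite{lieblich}, and semistability can be tested on it. Bogomolov's inequality and the tensor product theorem \cite[Chapter 3]{h-l} then show that $\Delta(\G_i)\geq0$ and that $\shom(\G_i,\G_j)\otimes K$ is $A'$-semistable.

Let $\ms J$ be the subsheaf of $\shom(\G_i,\G_j)\otimes K$ generated by its global sections. The class $c_1(\ms J)$ is effective, so
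$$c_1(\ms J)H\leq2c_1(\ms J)A'\leq2r^2(\kappa+1).$$
Quotients of $\ms J$ have non-negative degree, so the same number bounds the $H$-slopes of its subsheaves. The Le Potier-Simpson estimate \cite[3.3.1]{h-l} now bounds $\hom(\G_i,\G_j\otimes K)$. Together with $\hom(\G_i,\G_j)\leq1$, this gives (ii).

We have proved the last assertion. In particular, the complement of the $H$-semistable locus in $\bM(\Delta)$ has dimension at most $d-2$ when $\Delta$ is large. The rest follows from \ref{T:lieblich} and \ref{L:dim}(3), (4).
\end{proof}

\section{Non-algebraic surfaces}\label{S:nonalg}

Until the last two proofs, $X$ is a surface with $a(X)\leq1$.

\subsection{Local properties}

\subsubsection{The stack $\bM(\Delta)$}

\begin{para}\label{P:facts}
We recall some facts from \cite[Chapters IV--VI]{bhpv}. The intersection form on $\NS(X)_\R$ is negative semidefinite. If $a(X)=0$, then either $X$ is of class VII or its minimal model is a K3 surface or a torus.

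If $a(X)=1$, there is an elliptic fibration $\pi:X\to C$ with $\C(X)=\C(C)$, and every irreducible curve lies in a fiber. We fix a smooth fiber $f$. By semidefiniteness it is orthogonal to $\NS(X)$. On any elliptic surface, $K$ is represented by a divisor supported on fibers. Hence for such a divisor $D$ we have $K(D)\subset\pi^*M$ for some effective $M\in\Pic(C)$.

Finally, every vector bundle on $X$ has $\Delta\geq0$ \cite[Th\'eor\`eme 3.1]{banica-lepotier}. Applying this to $\send(\F^{\vee\vee})$ shows that $\Delta(\F)\geq0$ for every torsion free sheaf $\F$, twisted or not.
\end{para}

\begin{lem}\label{L:sections}
Let $\G$ be an untwisted torsion free sheaf. Its meromorphic sections form a vector space of dimension at most $\rk\G$ over $\C(X)$. Consequently $h^0(\G)\leq\rk\G$ if $a(X)=0$. If $a(X)=1$ and $M\in\Pic(C)$ is effective, then
$$h^0(\G\otimes\pi^*M)\leq h^0(\G)+\rk\G\cdot\deg M.$$
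\end{lem}
\begin{proof}
By Cramer's rule, a maximal set of generically independent meromorphic sections spans all the others over $\C(X)$. When $a(X)=1$, it follows that $\pi_*\G$ is a vector bundle of rank at most $\rk\G$.
\end{proof}

In particular, the meromorphic endomorphisms of an irreducible sheaf form a finite-dimensional division algebra over $\C(X)$.

\begin{defn}
If $a(X)=0$, let $\bM(\Delta)=\Tw(\Delta)$. If $a(X)=1$, let $\bM(\Delta)$ be the open substack on which $\Hom(\E,\E(-f))=0$.
\end{defn}

This stack contains every simple sheaf, and every sheaf which is semistable for some Gauduchon metric.

\begin{thm}\label{T:local}
Let $D$ be an effective divisor, with $D=0$ if $X$ is of class VII and $a(X)=0$. There is a constant $c>0$ such that the sheaves $\E\in\bM(\Delta)$ which are reducible or have
$$\Hom(\E^{\vee\vee},\E^{\vee\vee}\otimes K(D))_0\neq0$$
form a set of dimension at most $(1-c)\Delta+O(1)$. For large $\Delta$, the stack $\bM(\Delta)$ is normal and l.c.i.\ of pure dimension $d$, and its non-locally free points form a set of dimension less than $d$.
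\end{thm}

The main point is the following estimate, which we prove in section \ref{S:endomorphisms}.

\begin{prop}\label{P:traceless}
Suppose that $a(X)=1$, and let $M\in\Pic(C)$ be effective. There is a constant $c>0$ such that the irreducible locally free $\E\in\Tw(\Delta)$ with $\Hom(\E,\E\otimes\pi^*M)_0\neq0$ form a set of dimension at most $(1-c)\Delta+O(1)$.
\end{prop}

\begin{proof}[Proof of \ref{T:local}]
A reducible $\E\in\bM(\Delta)$ has a filtration with at least 2 factors, all irreducible. Condition (i) of \ref{P:filtered} holds by \ref{P:facts} and the Cauchy-Schwarz inequality. Condition (ii) holds by \ref{L:sections}, using the definition of $\bM(\Delta)$ and the simplicity of the factors. So the reducible sheaves form a set of dimension at most $\left(1-\frac1{2r}\right)\Delta+O(1)$.

Now let $\E$ be irreducible, so that $\E^{\vee\vee}$ is irreducible too. Let $\phi:\E^{\vee\vee}\to\E^{\vee\vee}\otimes K(D)$ be traceless. If $a(X)=0$, we claim that $\phi=0$. In class VII, a non-zero $\phi$ would have a non-zero determinant in $\H^0(K^{\otimes r})=0$. Otherwise $K$ is effective, and $\phi$ is an element of a finite-dimensional division algebra over $\C$. It is thus a scalar, and hence 0.

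If $a(X)=1$, let $\ell$ be the length of $\E^{\vee\vee}/\E$, so that $\Delta(\E^{\vee\vee})=\Delta-2r\ell\geq0$. By \ref{P:traceless}, \ref{L:quot}(1), and \ref{L:dim}(1), the sheaves with this colength which admit some $\phi\neq0$ form a set of dimension at most
$$(1-c)(\Delta-2r\ell)+(r+1)\ell+O(1).$$
We may assume that $c\leq1/2r$, and then this is at most $(1-c)\Delta+O(1)$.

The set we have bounded contains all obstructed points, so \ref{L:dim}(3) applies for large $\Delta$. Outside this set $\E^{\vee\vee}$ is simple and unobstructed. Among such sheaves, those with $\ell>0$ form a set of dimension at most $d-2r\ell+(r+1)\ell<d$.
\end{proof}

\subsubsection{Twisted endomorphisms on elliptic surfaces}\label{S:endomorphisms}

Suppose that $a(X)=1$. For a locally free $\E\in\Tw(\Delta)$, let $\iota(\E)$ be the supremum of the slopes of the non-zero subbundles of $\nu^*\E$, where $\nu:\widetilde\Gamma\to\Gamma\subset X$ runs over the normalizations of the irreducible curves in $X$.

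\begin{lem}\label{L:instability}
The following hold uniformly in the real number $n\geq0$.
\begin{enumerate}
\item The simple locally free $\E$ with $\iota(\E)>n$ form a set of dimension at most $\Delta-n+O(1)$.
\item If $\iota(\E)\leq n$ and $D$ is the pullback of an effective divisor of bounded degree on $C$, then $h^0(\send(\E)|_D)=h^1(\send(\E)|_D)=O(n+1)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\F\subset\nu^*\E$ have slope greater than $n$, with quotient $\ms Q$. The slope of $\ms Q$ is negative, so Riemann-Roch gives $h^1(\shom(\F,\ms Q))\geq n-1$. Consider the maps
$$\H^1(X,\send\,\E)\to\H^1(\Gamma,\send\,\E|_\Gamma)\to\H^1(\widetilde\Gamma,\shom(\F,\ms Q)).$$
The second is surjective. The first has cokernel of dimension at most $\hom(\E,\E\otimes K(\Gamma))$, which is $O(1)$ by \ref{L:sections}. Hence the kernel of the composite has dimension at most $\Delta-n+O(1)$. This kernel contains every first-order deformation along which $\F$ extends, with $\Gamma$ held fixed. The curves $\Gamma$ consist of finitely many components of singular fibers together with a 1-parameter family of smooth fibers. Letting $\Gamma$ move thus adds at most 1, and (1) follows from \ref{L:dim}(2).

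In (2), the Harder-Narasimhan slopes of each $\nu^*\E$ lie between $-(r-1)n$ and $n$. The sheaf $\O_D$ has a filtration of bounded length whose factors are invertible sheaves of bounded degree on irreducible curves. This bounds $h^0$. Moreover $\chi(\send(\E)|_D)=r^2\chi(\O_D)=0$.
\end{proof}

For an untwisted torsion free sheaf $\ms J\neq0$, put
$$\epsilon(\ms J)=-\ch_2(\ms J)=\frac{\Delta(\ms J)-c_1(\ms J)^2}{2\rk\ms J}.$$
This is additive, and \ref{P:facts} shows that $0\leq-c_1(\ms J)^2\leq2\rk(\ms J)\epsilon(\ms J)$. By Cauchy-Schwarz and Riemann-Roch, sheaves of bounded rank therefore satisfy
\begin{equation}\label{E:epsilon}
\tfrac12\epsilon(\ms J)-O(1)\leq-\chi(\ms J)\leq2\epsilon(\ms J)+O(1).
\end{equation}

\begin{lem}\label{L:rank}
Let $\E$ be irreducible and locally free with $\iota(\E)\leq n$. Let $\phi:\E\to\E\otimes\pi^*M$ be traceless and non-zero. Put $\G=\send\,\E$ and $\Phi=[\phi,\,\cdot\,]$. Then
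$$\rk\bigl(\Phi:\H^1(\G)\to\H^1(\G\otimes\pi^*M)\bigr)\geq\frac{\Delta}{20r^2}-O(n+1).$$
\end{lem}
\begin{proof}
After trivializing $M$ meromorphically, $\phi$ is a non-scalar element of a division algebra over $\C(C)$. Its minimal polynomial is irreducible, of some degree $m\geq2$. So at a general point $\phi$ is diagonalizable, with $m$ eigenvalues each of multiplicity $r/m$.

Let $\ms N=\ker\Phi$. Let $p$ be the meromorphic projection of $\G$ onto the generic image of $\Phi$, with kernel $\ms N$. Let $\ms N'\subset\G$ be the saturated subsheaf on which $p$ is the identity. It is locally free, of some rank $\rho$ with $0<\rho<r^2$.

The characteristic polynomial of $\Phi$ is a power of $t$ times $t^\rho+a_1t^{\rho-1}+\dots+a_\rho$, where $a_i\in\H^0(C,M^{\otimes i})$ and $\delta:=a_\rho\neq0$. Thus
$$\delta p=-(\Phi^\rho+a_1\Phi^{\rho-1}+\dots+a_{\rho-1}\Phi).$$
Let $D=\pi^*\operatorname{div}(\delta)$, the pullback of a divisor of degree at most $r^2\deg M$. Then $\delta p$ is a holomorphic map $\G\to\ms N'(D)$. Its square $\G\to\ms N'(2D)$ factors through $\Phi$, and it restricts to the natural inclusion on $\ms N'$. The rank in the statement is therefore at least that of $\H^1(\ms N')\to\H^1(\ms N'(2D))$.

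Since $\G/\ms N'$ is torsion free and $\O_{2D}(D)$ is trivial, $\ms N'(2D)|_{2D}$ embeds in $\G|_{2D}$. By \ref{L:instability}(2) and \eqref{E:epsilon}, the rank is at least
\begin{equation}\label{E:rank}
-\chi(\ms N')-h^0(\G|_{2D})\geq\tfrac12\epsilon(\ms N')-O(n+1).
\end{equation}

It remains to show that $\ms N'$ carries a fixed fraction of the discriminant. Let $\ms J$ be the image of the map $\ms N'\oplus(\ms N'\otimes\ms N')\to\G$ given by inclusion and composition of endomorphisms. The kernel of this map is torsion free, so
$$\epsilon(\ms J)\leq\epsilon(\ms N')+2\rho\,\epsilon(\ms N')-c_1(\ms N')^2\leq5r^2\epsilon(\ms N').$$

We claim that $\G(-3D)\subset\ms J$. Let $x_a$ and $x^a$ be local bases of $\G$ which are dual for the trace form. Computing with matrix units at a point where $\phi$ is diagonal gives
$$\sum_ap(x_a)p(x^a)=(r-r/m)\operatorname{id}.$$
For a local section $x$ of $\G$, write $\delta x=\delta p(x)+y$ with $y\in\ms N$. Since $\ms N\ms N'\subset\ms N'$, we have
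$$(r-r/m)\delta^2y=\sum_a\bigl(y\,\delta p(x_a)\bigr)\bigl(\delta p(x^a)\bigr)\in\ms J.$$
Hence $\delta^3x\in\ms J$, as claimed.

Thus $\G/\ms J$ is a quotient of $\G|_{3D}$, and $-\chi(\G/\ms J)\leq h^1(\G|_{3D})=O(n+1)$. Therefore
$$\Delta-r^2\chi(\O_X)=-\chi(\ms J)-\chi(\G/\ms J)\leq10r^2\epsilon(\ms N')+O(n+1).$$
Together with \eqref{E:rank}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of \ref{P:traceless}]
Apply \ref{L:dim}(2) to the linear space of pairs $(\E,\phi)$. A first-order deformation of $\E$ along which $\phi$ extends is killed by $\Phi$. By \ref{L:rank}, the sheaves in question with $\iota(\E)\leq n$ form a set of dimension at most $\Delta-\Delta/20r^2+O(n+1)$. By \ref{L:instability}(1), the others form a set of dimension at most $\Delta-n+O(1)$. Take $n=c\Delta$ with $c>0$ small.
\end{proof}

\subsection{Irreducibility}

\subsubsection{Outline and first cases}

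Since $\bM(\Delta)$ is normal for large $\Delta$, it is enough to prove that it is connected.

\begin{thm}\label{T:connected}
Suppose that $X$ is not a class VII surface with $a(X)=0$. For every $\m_r$-gerbe on $X$, some $\Tw(\Delta)$ is non-empty, and for large $\Delta$ the stack $\bM(\Delta)$ is connected whenever it is non-empty.
\end{thm}

\begin{remark}\label{R:nonempty}
Suppose that $\Tw(\Delta_1)\neq\emptyset$. By \ref{L:quot}(2), there are simple sheaves in $\Tw(\Delta)$ for all large $\Delta\equiv\Delta_1\pmod{2r}$, so $\bM(\Delta)\neq\emptyset$ for these values. For $\Delta$ in any other class it is empty, by \ref{L:quot}(3).
\end{remark}

The next two lemmas reduce \ref{T:connected} to the case of a relatively minimal elliptic surface. That case occupies sections \ref{S:models}--\ref{S:end}.

\begin{lem}\label{L:blowup}
Let $\sigma:X\to X_0$ be the blowup of a point $x$. If \ref{T:connected} holds for $X_0$, then it holds for $X$.
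\end{lem}
\begin{proof}
Let $\Gamma$ be the exceptional curve. The group $\H^2(X,\m_r)$ is generated by pullbacks and the class of $\Gamma$. By \ref{R:normalize}, we may thus work with a gerbe pulled back from $X_0$ and with determinant $\O(j\Gamma)$, where $0\leq j<r$.

Let $\V\in\bM_{X_0}(\Delta-j(r-j))$ be irreducible and locally free, and let $R\subset\V_x$ be a subspace of dimension $j$. The preimage of $R\otimes\O_\Gamma(\Gamma)$ in $\sigma^*\V(\Gamma)$ is an irreducible sheaf in $\bM_X(\Delta)$. For large $\Delta$ the pairs $(\V,R)$ form a connected set, by \ref{T:local} and \ref{L:dim}(4). It suffices to show that the sheaves obtained in this way are dense.

By \ref{T:local} with $D=\Gamma$, and by \ref{P:deformations}, the irreducible locally free $\E$ with $\E|_\Gamma\cong\O^{r-j}\oplus\O(-1)^j$ are dense. For such an $\E$, the kernel of $\E\to\O_\Gamma(-1)^j$ restricts on $\Gamma$ to an extension of $\O^{r-j}$ by $\O^j$. It is therefore of the form $\sigma^*\V$, and $\E$ arises from $\V$ as above.
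\end{proof}

\begin{lem}\label{L:k3}
Theorem \ref{T:connected} holds for K3 surfaces and tori.
\end{lem}
\begin{proof}
We follow the idea of \cite{huybrechts-schroer}. Choose $h\in\H^2(X,\Q)$ so close to a K\"ahler class that its $(1,1)$-part is K\"ahler. Let $g$ be the Ricci-flat metric in the latter class. Then $g$ is hyperk\"ahler, and $h$ is represented by a parallel self-dual form. A positive multiple of this form is the K\"ahler form of $g$ for a second complex structure. The resulting surface $X'$ is projective and is polarized by $h$. It carries the same $\m_r$-gerbe as $X$.

By the Kobayashi-Hitchin correspondence for twisted bundles \cite{perego}, the stable locally free points of $\Tw_X(\Delta)$ are in bijection with the gauge classes of irreducible anti-self-dual twisted $\mathrm{SU}(r)$-connections of discriminant $\Delta$. This bijection is a homeomorphism. Indeed, the proof in \cite[Chapter 4]{lubke-teleman} applies the implicit function theorem to forms with values in the endomorphism bundle, which is untwisted. The space of connections depends only on $g$ and the orientation, so the same description holds for $X'$.

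On $X'$ this space is non-empty for some $\Delta$, since \ref{P:projective} provides a stable sheaf whose reflexive hull we may take. It is connected for large $\Delta$, being Zariski open in an integral stack. On $X$ it is dense in $\bM(\Delta)$ by \ref{T:local}.
\end{proof}

\subsubsection{Projective models of elliptic surfaces}\label{S:models}

Let $\pi:X\to C$ be relatively minimal. The constructions in the following proof are Kodaira's \cite{kodaira}. Our only concern is to choose them so that the gerbe extends.

\begin{prop}\label{P:model}
There are a projective elliptic surface $\pi':X'\to C$ with a $\m_r$-gerbe, and a non-empty finite set $B\subset C$, such that
\begin{enumerate}
\item the two surfaces, with their gerbes, are isomorphic over $C\setminus B$;
\item on both surfaces, the fibers over $B$ are multiples of smooth elliptic curves (multiplicity 1 being allowed).
\end{enumerate}
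\end{prop}
\begin{proof}
We first reduce to the case where $f\neq0$ in $\H_2(X,\Q)$. Suppose that $f=0$. The sheaf $\R^2\pi_*\Q$ has a global section which is generically non-zero, and this section does not lift to $\H^2(X,\Q)$. By the Leray spectral sequence, $\H^2(C,\R^1\pi_*\Q)\neq0$. So the monodromy has non-zero coinvariants, and by duality it fixes a primitive vector. Let $\tau$ be the period for a basis beginning with this vector. Then $\exp(2\pi i\tau)$ is single-valued and bounded, hence constant. It follows that $\tau$ is constant and the monodromy is trivial. By Kodaira's classification, every fiber is a multiple of a smooth curve.

Remove the multiple fibers and one smooth fiber. What remains is a principal bundle over an open curve $C^\circ$, so it is a product $C^\circ\times T$ with $T=\C/\Lambda$. Its cohomology is torsion free, so $w$ lifts there to an integral class $h$. We may choose $h$ with $h\cdot f\neq0$.

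Let $U^*$ be a punctured disc around a deleted point. The class $h$ gives an alternating form on $\H_1(U^*\times T,\Z)=\Z\gamma\oplus\Lambda$ which is non-zero on $\Lambda$. Its kernel is generated by a primitive vector $k(\gamma-\lambda)$, where $\lambda\in\Lambda\otimes\Q$ has order $k$ modulo $\Lambda$. Let $\widetilde U$ be the disc with coordinate $v=u^{1/k}$, where $u$ is the coordinate on $U^*$. Take the quotient of $\widetilde U\times T$ by $(v,z)\mapsto(e^{2\pi i/k}v,z+\lambda)$ and glue it in by the map
$$(v,z)\mapsto\left(v^k,\ z-\frac{k\lambda}{2\pi i}\log v\right).$$
The new piece retracts onto a torus with fundamental group $(\Z\gamma\oplus\Lambda)/\Z k(\gamma-\lambda)$, so $h$ extends over it. Doing this at every deleted point gives a surface on which the gerbe extends and $f\neq0$.

We may now assume that there is an $h\in\H^2(X,\Z)$ with $h\cdot f>0$. Choose a further point $c\in C$ and a small disc $U$ around it over which $\pi$ is smooth, and put $U^*=U\setminus\{c\}$. Over a Stein open subset of $C$, the surface has $\H^2(\O)=0$. So $h$ is the class of an invertible sheaf $L^\circ$ over $C\setminus\{c\}$ and of an invertible sheaf $L_U$ over $U$. Over $U^*$, their quotient is the exponential of a section of $\R^1\pi_*\O$.

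The polarization $L_U$ identifies the vertical vector fields with $\R^1\pi_*\O$. Hence there is a vertical vector field over $U^*$ whose time 1 flow $t$ makes $t^*L_U$ and $L^\circ$ isomorphic on each fiber. They are then isomorphic, because $\Pic(U^*)=0$. Reglue the two pieces by $t$ to obtain $X'$. This surface carries an invertible sheaf $L$ with $L\cdot f>0$. Since $(L+nf)^2>0$ for large $n$, it is projective. The gerbe extends because $t$ is homotopic to the identity.
\end{proof}

\subsubsection{Split bundles near a fiber}

We now compare bundles on the two surfaces near a point of $B$, using a local form of the spectral decomposition of \cite{fmw}.

\begin{para}\label{P:atiyah}
Consider a $\m_r$-gerbe on an elliptic curve whose class has order $s$. There is a twisted invertible sheaf, and its degree has denominator $s$. Atiyah's classification \cite{atiyah} therefore gives the following. The stable twisted bundles of degree 0 have rank $s$. They are parametrized by an elliptic curve and are determined by their determinants. There is no $\Hom$ or $\Ext^1$ between non-isomorphic ones. A general twisted bundle of rank $r$ and trivial determinant is a sum of $r/s$ of them, whose determinants are general subject to having trivial product.

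The Heisenberg representation provides a twisted unitary local system of rank $s$. The associated bundle is polystable of degree 0 and rank $s$, hence stable.
\end{para}

\begin{para}\label{P:local}
Let $\pi:Y\to U$ be an elliptic fibration over a disc with coordinate $u$, carrying a $\m_r$-gerbe. Suppose that $\pi$ is smooth over $U^*$ and that the central fiber is $kF$ with $F$ a smooth elliptic curve. We shrink $U$, and any parameter space $S$, without comment.

The normalization of the base change $u=v^k$ is a smooth fibration $\widetilde Y\to\widetilde U$. It is an \'etale $\m_k$-cover of $Y$, and on the central fiber it induces a cyclic isogeny $T\to F$. The space $Y$ retracts onto $F$, and $Y^*=Y\setminus F$ has the homotopy type of a 3-torus. The map $\pi_1(Y^*)\to\pi_1(Y)$ is a split surjection. Hence the gerbe has the same order $s$ on $F$, on $Y$, and on $Y^*$.

The invertible sheaf $\R^1\pi_*\O_Y$ is generated by the image of $\H^1(f,\C)$, as one sees by taking $\m_k$-invariants on $\widetilde Y$. As an extension of its restriction to $U^*$, it thus depends only on $Y^*$.
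\end{para}

\begin{defn}
A twisted bundle of rank $r$ on $Y$, or on $F$, is \emph{split} if its pullback to $T$ is a direct sum of pairwise non-isomorphic stable bundles of degree 0.
\end{defn}

This is a Zariski open condition, and \emph{a general bundle of trivial determinant on $F$ is split}. Indeed, the pullback to $T$ of a stable bundle is polystable. Its endomorphism algebra is a twisted group algebra of a cyclic group, hence is commutative, so its summands are distinct. Moreover, the pullbacks of two stable bundles have a common summand only if the bundles differ by an element of the finite kernel of $\Pic^0(F)\to\Pic^0(T)$.

Let $\E$ be a split bundle on $Y$, or a family of them. By the vanishing in \ref{P:atiyah}, the relative Douady space over the base of the fibration is \'etale at each summand of $\E|_T$. So the pullback of $\E$ to $\widetilde Y$ decomposes uniquely as $\bigoplus\W_\alpha$, where the $\W_\alpha$ are stable and pairwise non-isomorphic on every fiber. The group $\m_k$ permutes these summands, and its orbits give a decomposition
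\begin{equation}\label{E:split}
\E=\bigoplus_i\E_i.
\end{equation}
A subbundle of $\E_i|_F$ of degree 0 pulls back to an invariant partial sum of one orbit. Hence $\E_i|_F$ is stable, and it has rank $s$.

\begin{lem}\label{L:unique}
Let $\E$ and $\E'$ be split bundles on $Y$.
\begin{enumerate}
\item An endomorphism of $\E|_{Y^*}$ extends to $Y$ if and only if its characteristic polynomial is bounded near $F$.
\item Let $\theta:\E|_{Y^*}\to\E'|_{Y^*}$ be an isomorphism. There are integers $n_i$ and an endomorphism $\psi$ of $\E|_{Y^*}$ such that $\theta\circ\exp(-\psi)$ extends to an isomorphism $\bigoplus\E_i(n_iF)\to\E'$. Moreover, $\psi$ acts on each $\W_\alpha$ by a convergent series in negative powers of $v$.
\item If $\det\theta$ is meromorphic along $F$, then $\Tr\psi=0$ and the order of $\det\theta$ along $F$ is $s\sum n_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Over $\widetilde U^*$, an endomorphism is given by one holomorphic function for each $\alpha$. This proves (1).

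After reindexing, $\theta$ carries $\W_\alpha$ to $\W'_\alpha$. By semicontinuity and stability, these two bundles are also isomorphic on $T$. The direct image of $\shom(\W_\alpha,\W'_\alpha)$ is therefore an invertible sheaf on $\widetilde U$, generated by an isomorphism. In terms of this generator, $\theta$ is a unit on $\widetilde U^*$. Such a unit is uniquely the product of $v^{n_\alpha}\exp(\psi_\alpha)$ and a unit on $\widetilde U$, where $\psi_\alpha$ involves only negative powers of $v$. By uniqueness, the collections $(n_\alpha)$ and $(\psi_\alpha)$ are $\m_k$-invariant, so they descend to $Y$. This gives (2).

In (3), the function $\exp(\Tr\psi)$ is meromorphic, which forces $\Tr\psi=0$. The order is then read off from (2).
\end{proof}

\begin{lem}\label{L:extend}
Let $Y$ and $Y'$ be as in \ref{P:local}, identified over $U^*$ together with their gerbes. Let $\E$ be a family of split bundles on $Y$, parametrized by a polydisc $S$. Then $\E|_{S\times Y^*}$ extends to a family of split bundles on $Y'$.
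\end{lem}
\begin{proof}
Each summand in \eqref{E:split} has the form $q_*\W$. Here $q:Y_1\to Y$ is the quotient of $\widetilde Y$ by the stabilizer of some $\W_\alpha$, and $\W$ is obtained from $\W_\alpha$ by descent. Thus $Y_1$ is a normalized base change $u=u_1^m$ of $Y$. Let $q':Y_1'\to Y'$ be the same normalized base change of $Y'$. It is finite and flat, and $Y_1'$ is again of the type considered in \ref{P:local}.

We first extend $\W$ to $Y_1'$. It is stable on every reduced fiber of $Y_1$. Its rank $s_1$ is therefore the order of the gerbe both on a general fiber and on $Y_1$, and hence also on $Y_1'$. Let $\W_0$ be the bundle on $Y_1'$ defined by a twisted unitary local system of rank $s_1$. It is stable on every reduced fiber.

The invertible sheaf $\det\W\otimes\det\W_0^{-1}$ on $S\times Y_1^*$ is untwisted. Its first Chern class is torsion, hence 0. So it equals $\exp(l)$ for a section $l$ of $\R^1\pi_*\O$, defined where $u_1\neq0$. Now $(\det\W)^{\otimes r}$ and $(\det\W_0)^{\otimes r}$ are topologically trivial on $S\times Y_1$ and on $Y_1'$, respectively. Thus $rl$ is the difference of two sections which are holomorphic at $u_1=0$, up to the image of a class in $\H^1(Y_1^*,\Z)$. By the last paragraph of \ref{P:local}, $l$ is holomorphic at $u_1=0$.

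Put $\W'=\W_0\otimes\exp(l/s_1)$, a bundle on $S\times Y_1'$. On each fiber with $u_1\neq0$, the bundles $\W$ and $\W'$ are stable with the same determinant, hence isomorphic. The product of $S$ with a punctured disc has trivial Picard group, so $\W\cong\W'$ on $S\times Y_1^*$.

Let $\E'$ be the sum of the bundles $q'_*\W'$. It extends $\E|_{S\times Y^*}$, and we must check that it is split. Its restriction to the reduced central fiber $F'$ is an iterated extension of direct images, under isogenies, of semistable bundles of degree 0. So $\E'|_{F'}$ is semistable of degree 0.

Make a base change after which both fibrations are smooth, and let $T'$ be the central fiber of the second. The conjugates of the $\W'$ give bundles $\W'_\alpha$ which extend the $\W_\alpha$ and are stable on $T'$. By \ref{P:local}, the two fibrations have the same relative Jacobian. The sections of it defined by $\det\W_\alpha\otimes\det\W_\beta^{-1}$ and by $\det\W'_\alpha\otimes(\det\W'_\beta)^{-1}$ agree away from the origin, hence everywhere. So the $\W'_\alpha|_{T'}$ are pairwise non-isomorphic. By semicontinuity each of them maps non-trivially to the semistable bundle $\E'|_{T'}$, and their ranks add up to $r$. Their direct sum is therefore $\E'|_{T'}$.
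\end{proof}

\begin{lem}\label{L:germs}
Any two germs along $F$ of split bundles with trivial determinant lie in a family of such germs over a connected smooth curve.
\end{lem}
\begin{proof}
We have $\H^2(Y,\O)=0$ and $\H^3(Y,\Z)=0$. So $Y$ carries twisted invertible sheaves $N$ of arbitrarily negative degree on $F$. If $N$ is sufficiently negative, a general map from $N^{\oplus(r-1)}$ to either bundle is the inclusion of a subbundle along the curve $F$, and hence near it. Both germs are thus extensions of $N^{\otimes(1-r)}$ by $N^{\oplus(r-1)}$. On the line joining their extension classes, all but finitely many members are split.
\end{proof}

\subsubsection{Companions}

Fix $X'$ and $B$ as in \ref{P:model}. Let $X^\circ$ be the common open subset, and let $F_j\subset X$ and $F_j'\subset X'$ be the reduced fibers over $B$.

\begin{defn}
A point of $\Tw_X$ or $\Tw_{X'}$ is \emph{split} if it is locally free and split near each fiber over $B$. Split sheaves $\E$ on $X$ and $\E'$ on $X'$, together with an isomorphism over $X^\circ$ which respects the trivializations of the determinants, are called \emph{companions}.
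\end{defn}

\begin{para}\label{P:choices}
Suppose that $\E$ is one companion of $\E'$. By \ref{L:unique}, the companions of $\E'$ are exactly the sheaves obtained by making, at each $F=F_j$, the following two changes.
\begin{enumerate}
\item[(a)] Replace $\bigoplus\E_i$ by $\bigoplus\E_i(n_iF)$, where $\sum n_i=0$.
\item[(b)] Reglue by $\exp(\psi)$, where $\psi$ is traceless and of the form described in \ref{L:unique}(2).
\end{enumerate}
The same holds with $X$ and $X'$ exchanged.
\end{para}

\begin{prop}\label{P:companions}
The gerbe on $X'$ can be chosen so that the following hold.
\begin{enumerate}
\item Every split sheaf on either surface has a companion.
\item In a family of split sheaves over a manifold, each point has a connected neighborhood $S$ such that every companion of a member over $S$ extends to a family of companions over all of $S$.
\item For companions, $\pi_*\send\,\E\cong\pi'_*\send\,\E'$ as algebras with trace.
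\item The difference $\eta=\Delta(\E')-\Delta(\E)$ is the same for all pairs of companions.
\end{enumerate}
\end{prop}
\begin{proof}
We work near one point of $B$, with the notation of \ref{L:extend}. Take a family of split germs on $Y$ with trivialized determinant, and extend it to a family $\E'$ on $Y'$. The direct image of $\det\E'$ on $S\times U$ is reflexive of rank 1, hence invertible. A generator vanishes only along $S\times F'$. The given trivialization differs from this generator by a unit $u^ne^g$ on $S\times U^*$. After multiplying the gluing isomorphism by $e^{\pm g/r}$, the trivialization is meromorphic, of some order $\nu$ along $F'$ which is constant on $S$.

By \ref{L:unique}(3) on $Y'$, the class of $\nu$ modulo $s$ depends only on the original germ. Twisting one summand of $\E'$ by multiples of $F'$ realizes every integer in this class. The class is locally constant in families, so by \ref{L:germs} it is the same for all germs. We may thus fix one value $\nu_j$ at each point of $B$.

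Every split sheaf on $X$ then gives a split sheaf on $X'$ with determinant $\O(\sum\nu_jF_j')$. Apply \ref{R:normalize} to this determinant. It is trivialized on $X^\circ$, so the gerbe is unchanged there. It has degree 0 on each $F_j'$, so splitness is preserved. For the new gerbe we have $\nu_j=0$. The analogous class in the opposite direction is also constant. It vanishes on the germs just constructed, so it is 0. This proves (1).

We have in fact constructed a family of companions over a small polydisc $S$. The changes (a) and (b) of \ref{P:choices} make sense over all of $S$, using the same integers and the same series at each point. This proves (2). Part (3) follows from \ref{L:unique}(1).

For (4), glue closed neighborhoods of $F_j$ and $F_j'$, with opposite orientations, along their common boundary. The two germs glue to a twisted bundle on the resulting closed 4-manifold. Up to sign, $\Delta(\E')-\Delta(\E)$ is the sum over $j$ of the discriminants of these bundles. Each such discriminant is locally constant in families. It is unchanged by (b), as the path $\exp(t\psi)$ shows. It is unchanged by (a), since a bundle of rank $s$ and degree 0 on $F_j$ has Chern character $(0,sF_j,0)$ and $\sum n_i=0$. By \ref{L:germs} it is therefore constant.
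\end{proof}

\subsubsection{End of the proof}\label{S:end}

It remains to deal with the discrete choices in \ref{P:choices}(a). We show that they become irrelevant after passing to subsheaves of finite colength, with a bound on the colength which is independent of the choices. The argument adapts the last step of the irreducibility proof in \cite{lieblich}, where a cokernel supported on an ample curve is twisted down until it can be moved.

\begin{lem}\label{L:together}
Let $\E'$ be a locally free split sheaf on $X'$, all of whose companions are irreducible. Let $\ell\geq r$. Then the subsheaves of colength $\ell$ of the companions of $\E'$ all lie in a single connected component of the corresponding stack $\bM_X(\Delta)$.
\end{lem}
\begin{proof}
Every sheaf below is meromorphically isomorphic to a companion of $\E'$. It is thus irreducible and lies in $\bM_X$.

By \ref{L:quot}(1), the subsheaves of colength $\ell$ of a given companion lie in one component. This component is unchanged by \ref{P:choices}(b), because of the family $\exp(t\psi)$. It therefore suffices to compare two companions $\E^1$ and $\E^2$ which differ at a single fiber $F$, with one $n_i$ equal to $1$, one equal to $-1$, and the rest equal to $0$.

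Let $\E^0=\E^1\cap\E^2$ and $\G=\E^0(F)|_F$. The bundle $\G$ is semistable of degree 0. The sheaves $\E^1$ and $\E^2$ are the preimages in $\E^0(F)$ of stable subbundles $\ms P_1,\ms P_2\subset\G$ of degree 0 and rank $s$.

Fix a point $x\in F$, and let $\ms P$ range over the elliptic curve of stable twisted bundles of degree 0 on $F$. The bundle $\shom(\ms P(-x),\G)$ is semistable of slope 1, so its $\H^1$ vanishes. Hence the spaces $\Hom(\ms P(-x),\G)$ form a vector bundle over that curve. The injective sheaf maps form a Zariski open, hence connected, subset of the total space.

Taking the preimages in $\E^0(F)$ of their images gives a connected flat family of torsion free sheaves with trivial determinant. The inclusions $\ms P_1(-x)\subset\G$ and $\ms P_2(-x)\subset\G$ give members which are subsheaves of colength $s$ in $\E^1$ and $\E^2$. All members agree away from $F$. We may therefore pass to a fixed subsheaf of colength $\ell-s$ at points of $X^\circ$, which completes the proof.
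\end{proof}

\begin{proof}[Proof of \ref{T:connected}]
By \ref{P:facts}, \ref{L:blowup}, and \ref{L:k3}, we may assume that $X$ is a relatively minimal elliptic surface. Choose $X'$ and its gerbe as in \ref{P:model} and \ref{P:companions}.

\emph{Existence.} By \ref{T:lieblich} and \ref{L:quot}(2), there is a sheaf $\E'$ on $X'$, locally free along the $F_j'$, with $\Hom(\E',\E'\otimes K_{X'}(\sum F_j'))_0=0$. By \ref{P:deformations} it deforms to a split sheaf. A companion of that sheaf is a point of some $\Tw_X(\Delta)$.

\emph{Two open substacks.} Choose an effective $M\in\Pic(C)$ with $K_X(\sum F_j)\subset\pi^*M$ and $K_{X'}\subset\pi'^*M$. Let
$$\bU(\Delta)\subset\Tw_X(\Delta),\qquad\bU'(\Delta)\subset\Tw_{X'}(\Delta+\eta)$$
be the open substacks of split sheaves which have no non-zero traceless endomorphism with values in the pullback of $M$. Their points are simple and unobstructed. By \ref{P:companions}(3) and (4), passing to a companion exchanges the two substacks. For large $\Delta$, the substack $\bU(\Delta)$ is dense in $\bM_X(\Delta)$, by \ref{T:local} and \ref{P:deformations}.

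\emph{Stability of companions.} Call a sheaf on either surface \emph{$f$-stable} if $c_1(\F)f<0$ for all subsheaves $\F$ with $0<\rk\F<r$. On $X$ this means that the sheaf is irreducible. On $X'$ it implies $(H+tf)$-stability for large $t$, since the $H$-degrees of subsheaves are bounded above. As $K_{X'}f=0$, the classes $H+tf$ with $t\geq0$ lie in $P$. So the $f$-stable sheaves on $X'$ belong to the stack $\bM_{X'}$ of \ref{P:projective}.

Suppose that a split sheaf $\E$, on either surface, has a saturated subsheaf $\F$ with $0<\rk\F<r$ and $c_1(\F)f\geq0$. On a general fiber near $B$, the bundle $\E$ is polystable of degree 0, so $\F$ is a direct summand there. Hence the direct image of $\shom(\E,\F)$ on $C$ has positive rank. This gives a non-zero, non-invertible meromorphic section of the direct image of $\send\,\E$. An irreducible sheaf on $X$ has no such section. By \ref{P:companions}(3), every companion $\E'$ of an irreducible split sheaf on $X$ is therefore $f$-stable, and every companion of $\E'$ is irreducible.

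\emph{Transport of components.} For large $\Delta$, the substack
$$\mathbf V=\bU'(\Delta)\cap\bM_{X'}(\Delta+\eta)$$
is connected, being Zariski open in an integral stack. To each $\E'\in\mathbf V$, attach the set of connected components of $\bU(\Delta)$ which contain a companion of $\E'$. By \ref{P:companions}(2) this set is locally constant on $\mathbf V$, hence constant. Every component of $\bU(\Delta)$ contains an irreducible sheaf, and the companions of that sheaf lie in $\mathbf V$. We conclude that every component of $\bU(\Delta)$ contains a companion of every point of $\mathbf V$.

\emph{A special point.} By \ref{R:nonempty} and \ref{T:local}, some $\bU(\Delta_*)$ contains an irreducible locally free sheaf. Fix a companion $\E'_*$ of it. If $\Delta$ is large and $\bM_X(\Delta)\neq\emptyset$, then $\Delta=\Delta_*+2r\ell$ with $\ell\geq r$. Choose a subsheaf $\E'\subset\E'_*$ of colength $\ell$ with quotient supported in $X^\circ$. Then $\E'$ is $f$-stable and lies in $\mathbf V$.

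The companions of $\E'$ are subsheaves of colength $\ell$ of companions of $\E'_*$. By \ref{L:together} they lie in a single component of $\bM_X(\Delta)$. That component therefore contains the dense substack $\bU(\Delta)$, and so $\bM_X(\Delta)$ is connected.
\end{proof}

\begin{proof}[Proof of the main theorem]
By \ref{R:normalize}, we may take a $\m_r$-gerbe and the trivial determinant.

Suppose that $X$ is not algebraic. Irreducible sheaves are stable, so parts (1) and (3) follow from \ref{T:local} and \ref{L:dim}(4). Part (2) follows from \ref{T:connected}, \ref{R:nonempty}, and \ref{L:dim}(4).

Suppose that $X$ is algebraic, hence projective. By the $\partial\bar\partial$-lemma, the degree defined by the metric is intersection with a class $A\in\NS(X)_\R$. After rescaling the metric, its fundamental form dominates a K\"ahler form in the class $H$. Then $A-H$ is nef, so $A\in P$ for a suitable $\kappa$. Parts (1) and (2) now follow from \ref{T:lieblich}, \ref{P:projective}, \ref{L:quot}, and \ref{L:dim}(4).
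\end{proof}

\begin{proof}[Proof of the corollary]
The stable vector bundles form an open substack of $\bM(\Delta)$, which is a $\m_r$-gerbe over their moduli space \cite{lubke-teleman}. Its complement has dimension less than $d$. This follows from \ref{T:local} in the non-algebraic case, and from \ref{P:projective} and the density of locally free sheaves \cite{gieseker-li,ogrady} in the projective case. By \ref{L:dim}(4) the moduli space is non-empty and connected. It is normal, and hence irreducible.
\end{proof}

\end{document}
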